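# Invariant Gibbs dynamics for the two-dimensional NLS with sine-Gordon nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global dynamics, preserving the Gibbs measure, for the Schrödinger equation on $\mathbb T^2$ with the renormalized nonlinearity $\sin(\beta\operatorname{Re}u)$ in the whole range $\beta^2<4\pi$. The result also covers gauge-invariant nonlinearities of Bessel type. A solution is a free wave rotated by a random nonlinear phase, plus a remainder in $L^2$. We estimate time averages along the nonlinear flow by integrating by parts in the Gibbs measure, and we treat the resonant interactions by a gauge transform of the linearized equation.

## 1. Introduction

### 1.1. The sine-Gordon measure and its dynamics

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $A=1-\Delta$. The complex Gaussian free field $\mu$ is the law of
$$u_0(x)=\frac1{2\pi}\sum_{n\in\mathbb Z^2}\frac{g_n}{\langle n\rangle}e^{in\cdot x},$$
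where all $\operatorname{Re}g_n$ and $\operatorname{Im}g_n$ are independent standard Gaussians. Almost surely, $u_0$ belongs to $H^{-s}$ for every $s>0$, but not to $L^2$. Nonlinear functions of $u_0$ therefore need renormalization.

For Wick-ordered powers, the Schrödinger dynamics with such data is well understood. Bourgain [1] constructed the invariant Gibbs dynamics in the cubic case. For higher powers, Oh and Thomann [14] obtained weak solutions, and Deng, Nahmod and Yue [5] obtained strong ones.

The basic non-polynomial interaction is that of the sine-Gordon model [7]. Its parabolic dynamics was constructed in [9, 2]. Its damped wave dynamics was constructed for $\beta^2<2\pi$ in [13]; see also [17]. These works use the smoothing of the linear propagator, which the Schrödinger group lacks. Robert [15] treated Schrödinger equations with exponential nonlinearity when the dispersion is strong enough for the Gibbs measure to live on functions. To our knowledge, no strong Schrödinger dynamics has been constructed for a renormalized non-polynomial nonlinearity.

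The new difficulty is one of size. Under a frequency cutoff $N$, a Wick power grows like a power of $\log N$, whereas the renormalized sine grows like $N^{\beta^2/4\pi}$.

### 1.2. A soft formulation of the main result

Let $\pi_N$ be the projection onto $\{|n|_\infty\le N\}$, and set
$$\sigma_N=\mathbb E(\operatorname{Re}\pi_Nu_0(x))^2=\tfrac1{2\pi}\log N+O(1).$$

**Theorem 1.** *Let $0<\beta^2<4\pi$ and $\lambda\in\mathbb R$. For $\mu$-almost every $u_0$, the solutions of*
$$i\partial_tu=Au+\lambda e^{\beta^2\sigma_N/2}\,\pi_N\sin(\beta\operatorname{Re}\pi_Nu),\qquad u(0)=u_0,$$
*converge as $N\to\infty$ in $C([-T,T];H^{-s})$ for all $T,s>0$. The limiting dynamics preserves the Gibbs measure.*

### 1.3. Renormalized equation and statements of the results

Identify $\mathbb C$ with $\mathbb R^2$. Let $\mathcal V_\beta$ be the class of real functions $G(z)=\int e^{i\xi\cdot z}\nu(d\xi)$, where $\nu$ is a finite complex measure on $\{|\xi|\le\beta\}$. This class is closed under differentiation. The Wick ordering of $G$ is
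$$G[N](x)=\int e^{i\xi\cdot\pi_Nu(x)+\sigma_N|\xi|^2/2}\,\nu(d\xi).$$

Fix $V\in\mathcal V_\beta$ and let $W_N=\int_{\mathbb T^2}V[N]\,dx$. The equation
$$i\partial_tu^N=Au^N+\pi_N\nabla V[N](u^N),\qquad u^N(0)=u_0,\tag{1.1}$$
has a global flow which preserves $d\rho_N=Z_N^{-1}e^{-W_N}d\mu$. Theorem 1 is the case $V=-\lambda\beta^{-1}\cos(\beta\operatorname{Re}z)$. Its angular average gives the gauge-invariant nonlinearity $\lambda J_1(\beta|u|)u/|u|$. Write $S(t)=e^{-itA}$.

**Theorem 2 (Almost sure global dynamics).** *Let $0<\beta^2<4\pi$ and $V\in\mathcal V_\beta$. For $\mu$-almost every $u_0$, the following hold.*

(i) *The sequence $u^N$ converges to a limit $u$ in $C([-T,T];H^{-s})$ for all $T,s>0$.*

(ii) *The limit ${:}\nabla V(u){:}=\lim_N\nabla V[N](u)$ exists as a space-time distribution, and $i\partial_tu=Au+{:}\nabla V(u){:}$.*

(iii) *We have*
$$u\in e^{-i\Theta(t)}S(t)u_0+C(\mathbb R;L^2),\qquad \Theta(t)=\lim_{N\to\infty}\frac1{8\pi^2}\int_0^t\!\int_{\mathbb T^2}(\Delta_zV)[N](u)\,dx\,dt'.$$

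**Theorem 3 (Invariance).** *Under the same assumptions, $\rho_N$ converges in total variation to a measure $\rho$ equivalent to $\mu$. The maps $\Phi_t:u_0\mapsto u(t)$ preserve $\rho$. For all $t,t'$, we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost surely.*

**Remark 1.1.** The value $\beta^2=4\pi$ is where the Wick-ordered sine of the free field ceases to exist as a random distribution [10]. We make no claim for $\beta^2\ge4\pi$. The solution is singled out as the limit of the whole sequence (1.1); we do not prove uniqueness among all weak solutions.

### 1.4. Outline of the argument

We join two truncations by a path of Hamiltonians and differentiate the solution along this path. The source term of the resulting linear equation is a negative power of $N$. Hence it suffices to show that the linearized flow grows at most like $N^{o(1)}$.

The Hessian of $W_N$ is large, but it oscillates in time. Up to a small error, each of its dyadic pieces is a divergence with respect to the Gibbs measure. Since the flow preserves that measure, the time integral of such a piece is again a divergence. Integration by parts then bounds this integral in terms of the linearized flow. The resulting bootstrap passes from a time interval of length $\tau$ to one of length $\tau^{1/2}$.

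A part of the Hessian of rank at most two does not oscillate, and it has size $\log N$. A gauge transform reduces its effect to $\sqrt{\log N}$, which is enough.

Several tools come from earlier work. Gauge transforms removing the resonant phase appear in [1, 5], and the tensor norms are those of [4]. Concentration by integration by parts belongs to Stein's method; see [3, 12], and [11] for matrices. For Young and rough integration in dispersive equations, see [8].

### 1.5. Organization of the paper

Section 2 collects notation and basic estimates. Section 3 compares two truncations, assuming the key estimate, Proposition 3.1. Section 4 proves Theorems 2 and 3, which contain Theorem 1. Proposition 3.1 is proved in Section 5, using a probabilistic lemma whose proof is in Appendix A.

## 2. Notations and preliminaries

Set
$$\delta=\frac{\beta^2}{4\pi}<1,\qquad \alpha=\frac{3-\delta}4\in\Big(\frac12,\frac34\Big),\qquad \gamma_0=\frac{1-\delta}{128},\qquad\gamma=\frac{\gamma_0}{16}.$$
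We work on a fixed interval $[0,T_0]$ with $T_0\ge1$; negative times are treated in the same way. Constants may depend on $V,\beta,T_0$. From now on $N,M$ are dyadic, $N$ is large, and $N'\in[N,2N]$, $M'\in[M,2M]$ are integers.

We regard $L^2(\mathbb T^2;\mathbb C)$ as a real Hilbert space with norm $\|\cdot\|$, and take gradients of functionals in this space. Put $u_K=\pi_Ku$, $\mathcal F_K=\sigma(u_K)$ and $p\odot q=p\otimes q+q\otimes p$. For $G\in\mathcal V_\beta$ and $K\le K'$,
$$|G[K]|\lesssim K^\delta,\qquad \mathbb E\big[G[K']\,\big|\,\mathcal F_K\big]=G[K].\tag{2.1}$$
Define
$$c_K(G)=\int_{\mathbb T^2}G[K]\,dx,\qquad G^\flat=\frac{\Delta_zG}{8\pi^2},$$
$$\mathsf C_{K,K'}=A^{-1}(\pi_{K'}-\pi_K),\qquad \mathfrak m_{K,K'}=\|u_{K'}-u_K\|^2-\mathbb E\|u_{K'}-u_K\|^2.$$

Following [6], we write $X\prec Y$ if $\mu(|X|>N^\epsilon Y)\lesssim_{\epsilon,D}N^{-D}$ for all $\epsilon,D>0$, uniformly in the other parameters.

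### 2.1. Deterministic tools

For continuous paths with values in normed spaces, let
$$[\![X]\!]_T=\sup_{I\subset[0,T]}|I|^{-\alpha}\Big\|\int_IX\,dt\Big\|,\qquad \|Z\|_{(T)}=\sup_{[0,T]}\|Z\|+T^\alpha[Z]_{C^\alpha},$$
where $I$ runs over intervals. If $[0,T]$ is split into $n$ intervals, then $[\![X]\!]_T$ is at most $n^{1-\alpha}$ times the largest seminorm on the pieces.

**Lemma 2.1.** *For any bounded bilinear product, $[\![XZ]\!]_T\lesssim[\![X]\!]_T\|Z\|_{(T)}$. If $\dot Z=XZ+g$, then*
$$\|Z\|_{(T)}\lesssim\exp\big(CT[\![X]\!]_T^{1/\alpha}\big)\big(\|Z(0)\|+T^\alpha[\![g]\!]_T\big).$$

*Proof.* The first bound is Young's inequality [16], valid since $2\alpha>1$. For the second, apply it on intervals of length $t_0$ with $t_0^\alpha[\![X]\!]_T\ll1$, absorb the term containing $Z$, and iterate. ∎

**Lemma 2.2.** *Given $K_1,\dots,K_j\ge1$, consider the linear map on the Hilbert tensor product defined by*
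$$\mathcal M(w\otimes h_1\otimes\dots\otimes h_j)(t,x)=S(t)w(x)\otimes\bigotimes_{i=1}^jK_i^{-1}S(t)\pi_{2K_i}h_i(x).$$

(i) *At fixed $t$, its norm into $L^2_x$ is $O(1)$. If $j\ge1$ and the factor $w$ is omitted, this norm is $O(1/\min K_i)$.*

(ii) *If $j\ge2$, its norm into $L^2([0,1]\times\mathbb T^2)$ is $O_\epsilon((\max K_i)^\epsilon/\min K_i)$.*

(iii) *If $j=1$, then $\mathcal M=\mathcal M_0+\mathcal M_1$, where both terms satisfy the first bound in (i). The norm of $\mathcal M_1$ into $L^2([0,1]\times\mathbb T^2)$ is $O(K_1^{-1/2})$. The tensor $\mathcal M_0(w\otimes h)$ is constant in $(t,x)$, with symmetric part $(8\pi^2K_1)^{-1}\langle w,\pi_{2K_1}h\rangle\,\mathrm{Id}$.*

*Proof.* Expand each real component in the waves $e^{\pm i(n\cdot x-\langle n\rangle^2t)}$. By Plancherel and Cauchy–Schwarz, the squared space-time norm is at most $C\prod K_i^{-2}$ times the largest number of solutions of
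$$\sum_{i=0}^j\pm n_i=k,\qquad\sum_{i=0}^j\pm|n_i|^2=l,\qquad |n_i|_\infty\le2K_i\quad(i\ge1).$$
At fixed time only the first equation is imposed, which gives (i).

A circle centered in $\frac12\mathbb Z^2$ has $O_\epsilon(K^\epsilon)$ lattice points in a square of side $K$. This follows from the divisor bound if the radius is $O(K^3)$. For larger radii there are at most two such points, since a lattice triangle has area at least $\frac12$.

For (ii), fix $n_3,\dots,n_j$. Two of $n_0,n_1,n_2$ carry the same sign. There are $O(\max(K_1,K_2)^2)$ choices for the third, and the other two then lie on circles and determine each other.

For (iii), let $\mathcal M_0$ collect the terms with opposite signs and $n_0=n_1$. It is the average of $K_1^{-1}e^{i\phi}w\otimes e^{i\phi}\pi_{2K_1}h$ over $x$ and $\phi$, which has the stated symmetric part. In all other terms, $n_1$ lies on a circle or a line, leaving $O(K_1)$ solutions. ∎

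### 2.2. Probabilistic estimates

**Lemma 2.3.** *For $G\in\mathcal V_\beta$, real $\varphi\in L^2$ and $K\le K'$,*
$$\mathbb E\exp\int(G[K']-G[K])\varphi\,dx\le\exp\big(CK^{2\delta-2}\|\varphi\|^2\big).$$

*Proof.* Suppose first that $K'\le2K$. Given $\mathcal F_K$, the integral is centered. By (2.1), it is Lipschitz in the remaining $g_n$ with constant $CK^{\delta-1}\|\varphi\|$. Gaussian concentration gives the conditional bound. The general case follows by successive conditioning over dyadic scales, since $\delta<1$. ∎

In particular, $W_N$ converges in every $L^p(\mu)$ with $p<\infty$, and $e^{\pm W_N}$ is bounded in these spaces. The same holds along all integer cutoffs. This proves the first assertion of Theorem 3.

We join $W_N$ to $W_{N'}$ in two stages. With $Q=\frac12c_N(V^\flat)\,\mathfrak m_{N,N'}$, put
$$W^\theta=\begin{cases}W_N+\theta Q,&0\le\theta\le1,\\(2-\theta)(W_N+Q)+(\theta-1)W_{N'},&1\le\theta\le2.\end{cases}$$
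The first stage gives the new modes $v=u_{N'}-u_N$ their resonant phase. Indeed,
$$\begin{aligned}\nabla Q&=c_N(V^\flat)v+\tfrac12\mathfrak m_{N,N'}\pi_N\nabla V^\flat[N],\\ \nabla^2Q&=c_N(V^\flat)(\pi_{N'}-\pi_N)+v\odot\pi_N\nabla V^\flat[N]+\tfrac12\mathfrak m_{N,N'}\pi_N\nabla^2V^\flat[N]\pi_N.\end{aligned}\tag{2.2}$$

Let $u^\theta$ solve $i\partial_tu=Au+\nabla W^\theta(u)$ with data $u_0$. This is a Hamiltonian ODE on $\pi_{2N}L^2$, together with the linear flow on the other modes. Its energy is coercive because $N^\delta\ll N^2$. Hence the flow is global,
$$\|u^\theta_{2N}(t)\|\le N^C(1+\|\pi_{2N}u_0\|),\tag{2.3}$$
and the probability measure $d\rho^\theta\propto e^{-W^\theta}d\mu$ is invariant.

For $K'\le2K$ and $|\lambda|\ll K^2$, a direct computation gives $\mathbb Ee^{\lambda\mathfrak m_{K,K'}}\le e^{C\lambda^2/K^2}$. Since $|Q|\lesssim N^\delta|\mathfrak m_{N,N'}|$, the density of $\rho^\theta$ and its reciprocal are bounded in $L^2(\mu)$. Thus $\prec$ has the same meaning under $\mu$ and under $\rho^\theta$.

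**Lemma 2.4.** *For $K\le K'\le2N$, the following bounds hold along $u^\theta(t)$, with the supremum taken over $t\in[0,T_0]$:*
$$|c_{K'}(G)-c_K(G)|\prec K^{\delta-1},\qquad|c_K(G)|+\|u_K\|_{L^\infty}\prec1.$$
*If also $K\le N$ and $K'\le2K$, then*
$$|\mathfrak m_{K,K'}|\prec K^{-1},\qquad\|\mathsf C_{K,K'}\nabla W^\theta\|_{L^\infty}\prec K^{\delta-2}.$$

*Proof.* By (2.3), all these quantities are $N^C$-Lipschitz in $(t,x)$ when $\|\pi_{2N}u_0\|\le N$. By invariance and a union bound, it suffices to consider a single point at time zero.

All bounds but the last follow from Lemma 2.3 and the Gaussian estimates above. For the last, the kernel of $\mathsf C_{K,K'}$ has $L^2$ norm $O(K^{-1})$. Its $L^1$ norm is $O(K^{-2}\log^2(2K))$, since the cutoffs are squares. Split $\nabla V[N']$ as $\nabla V[K]+(\nabla V[N']-\nabla V[K])$, and apply (2.1) to the first term and Lemma 2.3 to the second. The terms $\nabla V[N]$ and $\nabla V^\flat[N]$ are treated identically. Finally, $\mathsf C_{K,K'}v(x)$ is Gaussian with variance $O(K^{-4})$. ∎

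## 3. Local theory: comparison of two truncations

### 3.1. The non-resonant parts

We remove the resonant interactions from the gradient and the Hessian by setting
$$\begin{aligned}b_K(G)&=\nabla G[K]-c_K(G^\flat)u_K,\\ a_K&=\nabla^2V[K]-u_K\odot b_K(V^\flat)-c_K(V^{\flat\flat})\,u_K\otimes u_K.\end{aligned}\tag{3.1}$$
Here $\nabla^2V[K]$ acts on $L^2$ by multiplication. Along a path $u(t)$, the symbols $[\![b]\!]_T$ and $[\![a]\!]_T$ always refer to $S(-t)b(u(t))$ and $S(-t)a(u(t))S(t)$. Define
$$\begin{aligned}\Gamma_M(u;T)={}&M^{-1}\sup_t\|u_M\|+M^\gamma\max_{M',\,G\in\{V,V^\flat\}}\Big\{[\![a_{M'}-a_M]\!]_T+[\![b_{M'}(G)-b_M(G)]\!]_T\\&+\sup_t|c_{M'}(G^\flat)-c_M(G^\flat)|+M^\delta\sup_t|\mathfrak m_{M,M'}|\Big\},\end{aligned}$$
with suprema over $[0,T]$. By (2.1),
$$\Gamma_M(u;T)\lesssim M\big(1+\sup_t\|u_{2M}\|\big)^2.\tag{3.2}$$
If $\Gamma_M(u;T)\le\Lambda$ with $\Lambda\ge1$, and $d=\sup_t\|\pi_{2M}(u-\tilde u)\|\le1$, then (2.1) and Bernstein's inequality give
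$$|\Gamma_M(u;T)-\Gamma_M(\tilde u;T)|\lesssim M^3\Lambda^2d.\tag{3.3}$$

The key estimate is the following.

**Proposition 3.1.** *Uniformly in $M\le N$, $N'$ and $\theta$, we have $\Gamma_M(u^\theta;T_0)\prec M^{-\gamma}$.*

Let $\eta$ be the reciprocal of a large integer. Let $\Omega_N$ be the event that $\Gamma_M(u^\theta;T_0)\le1$ for all $N^\eta\le M\le N$, all $N'$, and all $\theta\in[0,2]\cap N^{-10}\mathbb Z$. By Proposition 3.1,
$$\mu(\Omega_N^c)\lesssim_DN^{-D}\quad\text{for every }D.\tag{3.4}$$

### 3.2. Gauge transform of the linearized equation

Put $\gamma_1=\gamma/8$.

**Lemma 3.2.** *There is $C_1$ such that the following holds for small $\eta$ and large $N$. Let $u_0\in\Omega_N$, $T\le T_0$ and $1\le\Lambda\le N^{4\eta}$. Suppose that $T\Lambda^{C_1}\le(\log N)^{\gamma_1}$, and that $\Gamma_M(u^N;T)\le\Lambda$ for all $M<N^\eta$. Then, for every $N'$,*
$$\sup_{[0,T]}\|\pi_N(u^{N'}-u^N)\|\le N^{-\gamma_1}.\tag{3.5}$$

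*Proof.* **Step 1: the coefficients.** Fix $\theta$, and assume that
$$\Gamma_M(u^\theta;T)\le3\Lambda\quad\text{for all }M\le N.\tag{3.6}$$
Summing over scales, the seminorms of $a_K,b_K$ and the suprema of the corresponding $c_K$ are $O(\Lambda^C)$ for $K=N,N'$.

Let $\ell=\sqrt{\log N}$ and $U=S(-t)u^\theta_N$. Each dyadic shell of $u^\theta$ has norm $O(\Lambda)$, so $\|U\|\lesssim\Lambda\ell$. The equation, the identity $\nabla W_K=\pi_Kb_K(V)+c_K(V^\flat)u_K$ and (2.2) give
$$\|U\|_{(T)}+[\![\dot U]\!]_T\lesssim\Lambda^C\ell,\qquad\|S(-t)v\|_{(T)}\lesssim\Lambda^C.$$
Insert (3.1) into $\nabla^2W_K=\pi_K\nabla^2V[K]\pi_K$ and into (2.2), and write $u_{N'}=u_N+v$. Lemma 2.1 yields
$$S(-t)\nabla^2W^\theta S(t)=\mathsf a+U\odot\mathsf b+\mathsf c\,U\otimes U,\qquad[\![\mathsf a]\!]_T+[\![\mathsf b]\!]_T+\sup_t|\mathsf c|\lesssim\Lambda^C,$$
where $\mathsf a,\mathsf b$ already include the conjugation by $S(t)$.

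**Step 2: the gauge.** The function $w=S(-t)\partial_\theta u^\theta$ vanishes at $t=0$ and solves
$$i\dot w=\mathsf aw+\mathsf b\langle U,w\rangle+U\langle\mathsf b+\mathsf cU,w\rangle+g,\qquad g=S(-t)\nabla\partial_\theta W^\theta.\tag{3.7}$$
Define $\vartheta(t)=\int_0^t\langle\mathsf b+\mathsf cU,w\rangle\,dt'$ and $\tilde w=w+i\vartheta U$. Since $\langle U,iU\rangle=0$,
$$\begin{aligned}i\dot{\tilde w}&=\mathsf a\tilde w+\mathsf b\langle U,\tilde w\rangle-\vartheta\big(\mathsf a(iU)+\dot U\big)+g,\\ \dot\vartheta&=\langle\mathsf b+\mathsf cU,\tilde w\rangle-\vartheta\langle\mathsf b,iU\rangle.\end{aligned}$$
Each coefficient now contains $U$ at most once, so its seminorm is $O(\Lambda^C\ell)$. Choose $C_1$ large. Since $\gamma_1+\frac1{2\alpha}<1$, we have $T(\Lambda^C\ell)^{1/\alpha}=o(\log N)$. Lemma 2.1 then gives
$$\sup_t\|w\|\le N^{o(1)}\Lambda^C[\![g]\!]_T.\tag{3.8}$$

**Step 3: the source.** For $\theta>1$, with $b_K=b_K(V)$ and $c_K=c_K(V^\flat)$,
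$$S(t)g=\pi_{N'}(b_{N'}-b_N)+(\pi_{N'}-\pi_N)b_N+(c_{N'}-c_N)u_{N'}-\tfrac12\mathfrak m_{N,N'}\pi_N\nabla V^\flat[N].$$
In the second term, write $b_N=(b_N-b_L)+b_L$ with dyadic $L\sim N^{1/4}$, and use
$$\|(1-\pi_N)b_L\|\lesssim N^{-1}L^{1+\delta}\|u_L\|.$$
By (3.6), $[\![g]\!]_T\lesssim\Lambda^C\ell N^{-\gamma/4}$.

For $\theta<1$, (2.2) gives only $[\![g]\!]_T\lesssim\Lambda^C$. In this stage, however, $\|v(t)\|$ is independent of $t$ and $\theta$, so $\langle v,\partial_\theta u^\theta\rangle=0$. Thus $\pi_Nw$ solves a closed equation of the form (3.7), with coefficients compressed by $\pi_N$. Its source $\pi_Ng$ is $O(\Lambda N^{-\gamma})$.

In both stages, for small $\eta$, (3.8) yields
$$\sup_t\|\partial_\theta u^\theta\|\le N,\qquad\sup_t\|\pi_N\partial_\theta u^\theta\|\le\tfrac12N^{-\gamma_1}.\tag{3.9}$$

**Step 4: continuity in $\theta$.** Let $[0,\theta_*]$ be the maximal interval on which (3.6) holds. On this interval we apply (3.3) and (3.9). For $M<N^\eta$, compare $u^\theta$ with $u^N$. For $M\ge N^\eta$, compare it with the solution at the preceding point of $N^{-10}\mathbb Z$. Both comparisons give $\Gamma_M(u^\theta;T)\le2\Lambda$. Hence $\theta_*=2$, and integrating (3.9) proves (3.5). ∎

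## 4. Global dynamics and invariance of the Gibbs measure

Fix $\eta\le\gamma_1/4$ as in Lemma 3.2, and write $N_M=M^{1/\eta}$.

### 4.1. Uniform bounds on short intervals

Let $R$ be large and dyadic, and set $\Lambda=R^4$ and $T=\Lambda^{-C_1}$. We claim that, on $\Sigma_R=\bigcap_{N\ge N_R}\Omega_N$, every $N\ge N_R$ satisfies (3.5) and
$$\Gamma_M(u^N;T)\le2\quad(R\le M\le N),\qquad\Gamma_M(u^N;T)\le R^4\quad(M<R).\tag{4.1}$$

We argue by induction on $N$. For $M\ge N^\eta$, the first bound is part of the definition of $\Omega_N$. For $R\le M<N^\eta$, the earlier cases of (3.5) give
$$\sup_t\|\pi_{2M}(u^N-u^{N_M})\|\lesssim N_M^{-\gamma_1}\le M^{-4}.$$
Since $\Gamma_M(u^{N_M};T)\le1$, the first bound follows from (3.3). Its case $M=R$ gives $\|\pi_Ru^N\|\le2R$, so (3.2) gives the second bound. Lemma 3.2 now gives (3.5) for $N$, completing the induction.

### 4.2. Proof of Theorem 2

Given $N$, choose $R\sim(\log N)^\kappa$ with $\kappa>0$ small. Cover $[0,T_0]$ by $O(T^{-1})$ intervals of length $T=R^{-4C_1}$. By (3.4) and the invariance of $\rho_N$, the solution $u^N$ lies in $\Sigma_R$ at all their left endpoints, except on an event of probability $O_D(R^{-D})$. Outside this event,
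$$\Gamma_M(u^N;T_0)\lesssim R^{4C_1+4}\qquad(M\le N).$$
For small $\kappa$, Lemma 3.2 therefore applies on all of $[0,T_0]$, except on an event of probability $O((\log N)^{-2})$. These probabilities are summable over dyadic $N$. Almost surely, then, $\Omega_N$ and (3.5) hold on $[0,T_0]$ for all large $N$.

On $\Omega_N$, the shells $(\pi_{N'}-\pi_N)u^N$ and $(\pi_{N'}-\pi_N)u^{N'}$ are bounded in $L^2$. Above frequency $N'$, the two solutions agree. Hence
$$\|u^{N'}-u^N\|_{C([0,T_0];H^{-s})}\lesssim N^{-\gamma_1}+N^{-s},$$
which proves (i).

The comparison with $u^{N_M}$ from Subsection 4.1 now applies on $[0,T_0]$. It gives $\Gamma_M(u^N;T_0)\le2$ for $M_0\le M\le N$, with a random $M_0$. The same bounds hold for $u$ by (3.3). Thus the limits
$$B(t)=\lim_{K\to\infty}\int_0^tS(-t')\,b_K(V)(u(t'))\,dt',\qquad c(t)=\lim_{K\to\infty}c_K(V^\flat)(u(t))$$
exist in $C^\alpha_tL^2$ and $C_t$, respectively. By dominated convergence over scales, the same limits result from taking $K=N$ and replacing $u$ by $u^N$. Passing to the limit in (1.1), we obtain
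$$S(-t)u(t)=u_0-iB(t)-i\int_0^tc(t')S(-t')u(t')\,dt'.$$
Since $\nabla V[K]=b_K(V)+c_K(V^\flat)u_K$, this proves (ii). Finally, $\Theta=\int_0^tc$, and
$$e^{i\Theta(t)}S(-t)u(t)-u_0=-i\int_0^te^{i\Theta}\,dB\in C_tL^2.$$
This proves (iii). ∎

### 4.3. Proof of Theorem 3

Let $\Phi^N_t$ be the flow of (1.1). It preserves $\rho_N$ and converges almost surely to $\Phi_t$. Since $\rho_N\to\rho$ in total variation, $\Phi_t$ preserves $\rho$.

For the group property, we let $N\to\infty$ in $\Phi^N_{t+t'}=\Phi_t^N\circ\Phi^N_{t'}$. First replace $\Phi^N_t$ by the continuous map $\Phi^K_t$. By invariance and Theorem 2(i), the error tends to zero in probability as $K\to\infty$, uniformly in $N\ge K$. Letting $N\to\infty$ and then $K\to\infty$ proves the claim. ∎

## 5. Nonlinear estimate

We now prove Proposition 3.1. Write $u=u^\theta$ and $W=W^\theta$, and let $S(t)m(t)$ be the derivative of the flow on $\pi_{2N}L^2$. Since $m$ is symplectic, $m^{-1}$ satisfies the same norm bounds as $m$. For $N^{-2}\le\tau\le1$, consider the hypothesis
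$$\|m\|_{(\tau)}\prec1.\tag{$H_\tau$}$$

### 5.1. Probabilistic estimate

A *tensor* will be a multilinear form in $(w,z,h_1,\dots,h_j)$ or $(w,h_1,\dots,h_j)$. A *flattening* places $w$ on the left, $z$ on the right if present, and each $h_i$ on either side. This defines an operator between Hilbert tensor products. We let $\|X\|$ be the largest operator norm of a flattening. In $[\![X]\!]_\tau$, the tensor is evaluated at $u(t)$, and $S(t)$ is applied to every argument.

A *node on the shell* $(K,K']$, where $K'\le2K$, is a smooth tensor-valued function $X$ of $u_{K'}$ with $\mathbb E[X|\mathcal F_K]=0$. Let $P_s$ be the Mehler operator on this shell: it replaces $u_{K'}-u_K$ by $s$ times itself plus $\sqrt{1-s^2}$ times an independent copy, and averages over the copy. We associate with $X$ two tensors having one more argument:
$$X'=K^{-1}\nabla X,\qquad X''=K^2\mathsf C_{K,K'}\int_0^1P_sX'\,ds.$$
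The multiplier acts on the new argument.

**Lemma 5.1.** *Assume $(H_\tau)$. Let $X$ be a node with $K\le N$, whose arguments range over spaces of dimension at most $N^C$. Suppose that $X$ and its first two derivatives are bounded by $N^C(1+\|u_{K'}\|)^C$. If $\varepsilon\ge N^{-1}$ is deterministic and*
$$[\![X']\!]_\tau+[\![X'']\!]_\tau+\sup_{t\le\tau}\|K^{-1}X''(\,\cdot\,,\nabla W)\|\prec\varepsilon,$$
*then $[\![X]\!]_\tau\prec\varepsilon$.*

The proof is in Appendix A.

### 5.2. One dyadic scale

Let $L_1,L_2$ be the largest dyadic numbers not exceeding $M^{1/8},M^{1/64}$, respectively. In this section $v=u_{M'}-u_M$ and $y=u_M-u_{L_1}$. For $G\in\{V,V^\flat\}$, define
$$\begin{aligned}\mathbf b&=\nabla G[M']-\nabla G[M]-c_{L_1}(G^\flat)\,v,\\ \mathbf a&=\nabla^2V[M']-\nabla^2V[M]-v\odot\nabla V^\flat[L_1]-c_{L_2}(V^{\flat\flat})\big(v\odot y+v\otimes v-\mathsf C_{M,M'}\big).\end{aligned}$$
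Both are nodes on $(M,M']$. We call the first difference in each formula the *local part*, and the remaining terms the *counterterms*.

**Lemma 5.2.** *Under $(H_\tau)$, we have $[\![\mathbf a]\!]_\tau+[\![\mathbf b]\!]_\tau\prec M^{-\gamma_0}$.*

*Proof.* Until Step 4, we restrict $w,z$ to frequencies at most $N^{C_*}$, where $C_*$ is an arbitrary fixed constant.

**Step 1: a tree of depth three.** The nodes of generation $0$ are $\mathbf a$ and $\mathbf b$. Let $X$ be a node of generation $g\in\{0,1\}$ on $(K,K']$, and let $Y$ be $X'$ or $X''$. We decompose $Y$ into three parts:

- the terms in which the new derivative falls on a counterterm coefficient, namely $c_{L_1}$, $c_{L_2}$ or $\nabla V^\flat[L_1]$;
- the conditional expectation of the rest given $\mathcal F_{L_{g+1}}$;
- the martingale differences of the rest on the dyadic shells between $L_{g+1}$ and $K$, and on $(K,K']$.

The first two parts are *leaves*. The differences are the nodes of generation $g+1$. For a node $X$ of generation $2$, both $X'$ and $X''$ are leaves.

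The counterterms have degree at most two in $(y,v)$, so nodes of generation $2$ have only a local part. The tree has $O(\log^2N)$ members.

Conditional expectations and Mehler operators map Wick exponentials to Wick exponentials. Hence the local part of each tensor in the tree is a superposition, of bounded total mass, of forms
$$\int_{\mathbb T^2}F(x)\,(\xi\cdot w)(\xi\cdot z)\prod_i\big(\xi\cdot K_i^{-1}Q_ih_i\big)\,dx,\qquad|\xi|\le\beta.\tag{5.1}$$
The factor containing $z$ is absent for $\mathbf b$. The $K_i$ are the non-increasing scales of the successive ancestors, and $Q_i$ is a bounded multiplier supported in $\{|n|_\infty\le2K_i\}$. The function $F$ is a Wick exponential of $Q_0u$, where $0\le Q_0\le1$ is constant on each shell. If the tensor is $\mathcal F_{2K}$-measurable, then $|F|\lesssim K^\delta$.

**Step 2: the leaves.** We show that each leaf has seminorm $\prec M^{-\gamma_0}$. By Cauchy–Schwarz, a flattening of the time integral of (5.1) over $I$ is bounded by $\sup|F|$ times two norms of maps into $L^2(I\times\mathbb T^2)$. These are the maps of Lemma 2.2, one for each side. Part (i) of that lemma always gives the bound $C|I|\sup|F|$. If we also have the bound $C|I|^{1/2}\zeta\sup|F|$, interpolation gives
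$$C|I|^\alpha\,\zeta^{(1+\delta)/2}\sup|F|.\tag{5.2}$$
We now find $\zeta$ for each kind of leaf, up to factors $M^\epsilon$.

*(a) Derivatives of coefficients.* By Lemma 2.4 and Bernstein's inequality, these leaves have fixed-time norm $\prec L_1^2/M$ in generation $0$, and $\prec L_2/L_1$ in generation $1$. Both bounds suffice.

*(b) Conditional expectations in generation $0$.* For $\mathbf a$, up to a bounded multiplier on $h$ supported in $(M,M']$, the leaf is
$$\frac1M\Big\{\int\nabla^3V[L_1](h,w,z)\,dx-\langle h,w\rangle\langle\nabla V^\flat[L_1],z\rangle-\langle h,z\rangle\langle\nabla V^\flat[L_1],w\rangle\Big\}.$$
Consider the flattening $(h,w)\,|\,z$; the other one is symmetric. In Lemma 2.2(iii), the contribution of $\mathcal M_0$ cancels the first counterterm exactly. The contribution of $\mathcal M_1$ gives $\zeta=M^{-1/2}$. The second counterterm has norm $O(L_1^\delta/M)$ in this flattening.

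For $\mathbf b$, the leaf is
$$\frac1M\Big\{\int\nabla^2G[L_1](h,w)\,dx-c_{L_1}(G^\flat)\langle h,w\rangle\Big\}.$$
The same cancellation occurs when $h,w$ are on the same side. Otherwise the norm is $O(L_1^\delta/M)$. In all cases, (5.2) gives $L_1^\delta M^{-1/4}\le M^{-1/8}$.

*(c) Conditional expectations in generation $1$.* Let $K\ge L_1$ be the scale of the node. Since the node is a martingale difference, only directions $h'$ in its shell survive the conditional expectation. The part in which $h$ has frequency at most $L_1$ has norm $O(L_2^\delta L_1/M)$. Up to bounded multipliers, the rest of the leaf for $\mathbf a$ is
$$\frac1{MK}\Big\{\int\nabla^4V[L_2](h,h',w,z)\,dx-c_{L_2}(V^{\flat\flat})\big(\langle h,w\rangle\langle h',z\rangle+\langle h,z\rangle\langle h',w\rangle\big)\Big\}.$$

If $h,h'$ are on the same side, Lemma 2.2(ii) gives $\zeta=K^{-1}$, and both counterterms have norm $O(L_2^\delta/K)$. In the flattening $(h,w)\,|\,(h',z)$, the term with $\mathcal M_0$ on both sides cancels the first counterterm. Every other local term contains $\mathcal M_1$ and gives $\zeta=K^{-1/2}$. The second counterterm has norm $O(L_2^\delta/(MK))$. The remaining flattening is symmetric.

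For $\mathbf b$ there is no counterterm. We get $\zeta=K^{-1}$ from Lemma 2.2(ii) if all arguments are on the left, and from the second bound in Lemma 2.2(i) otherwise. Altogether, (5.2) gives $L_2^\delta L_1^{-1/4}\lesssim L_2^{-1}$.

*(d) Leaves in generation $2$.* There are three arguments $h_i$. Their smallest scale is some $K\ge L_2$, and $|F|\lesssim K^\delta$. At least two of them lie on the same side. Lemma 2.2(ii), or the second bound in Lemma 2.2(i) if that side contains neither $w$ nor $z$, gives $\zeta=K^{-1}$. Thus (5.2) gives
$$K^{-(1-\delta)/2}\lesssim M^{-\gamma_0}.$$

**Step 3: from the leaves to the root.** For a node on $(K,K']$, the tensor $K^{-1}X''(\cdot,\nabla W)$ is obtained by differentiating in the direction $\mathsf C_{K,K'}\nabla W$. By Lemma 2.4, this direction has $L^\infty$ norm $\prec K^{\delta-2}$. Formula (5.1) and Lemma 2.2(i) bound the local part by $\prec K^{2\delta-2}$. The counterterms satisfy the same bound, since their coefficients are $O(K^\delta)$ and $\|u_{2N}\|\prec1$.

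As $K\ge L_2$, this is $\prec M^{-\gamma_0}$. We may now apply Lemma 5.1 successively in generations $2$, $1$ and $0$. This proves the lemma for the restricted arguments $w,z$.

**Step 4: arbitrary frequencies.** Assume $\|\pi_{2N}u_0\|\le N$; the complement has probability $O_D(N^{-D})$. By (2.3), the functions appearing in $\mathbf a,\mathbf b$ and their first time derivatives have $C^1_x$ norms at most $N^C$. We may therefore truncate them in frequency at a sufficiently large power $P$ of $N$, with error $O(N^{-10})$. This settles $\mathbf b$.

For $\mathbf a$, almost orthogonality reduces the estimate to inputs with Fourier support in a square of side $P$, centered at some $n_0\in\mathbb Z^2$. Take $C_*$ with $N^{C_*}\ge P^{43}$. It remains to treat $|n_0|\ge P^{42}$.

On such a square the counterterms vanish, and the local part has the form $w\mapsto f_1w+f_2\bar w$. One integration by parts in time shows that the $f_2$ term is negligible. The matrix entries of the $f_1$ term are
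$$\int_I\widehat f_1(t,k)\,e^{it(|n+k|^2-|n|^2)}\,dt,\qquad|k|_\infty\le P.$$
For the same reason, those with $|k\cdot n_0|\ge P^{40}$ contribute $O(N^{-10}|I|^\alpha)$ in total.

Since $|n_0|\ge P^{42}$, the remaining $k$ are collinear. If only $k=0$ remains, the operator is a scalar, which is controlled by any square already treated. Otherwise, pick a remaining $k_0\ne0$ and choose $n_1\in n_0+\mathbb Zk_0^\perp$ with $P^{42}\le|n_1|\le2P^{42}$. The squares centered at $n_0$ and $n_1$ have identical entries for $k\parallel k_0$, and negligible entries for the other $k$. The square at $n_1$ is covered by Step 3. ∎

### 5.3. Proof of Proposition 3.1

Assume $(H_\tau)$. Summing Lemma 5.2 for $\mathbf b$ over scales and using Lemma 2.4, we obtain
$$[\![\nabla G[K]]\!]_\tau\prec1\qquad(K\le2N,\ G\in\{V,V^\flat\}).$$
The equation then gives
$$\|S(-t)u_{2N}\|_{(\tau)}\prec1.\tag{5.3}$$
By Lemma 2.1, the counterterms in $\mathbf a$ have seminorm $\prec1$. Summing Lemma 5.2 for $\mathbf a$, and using (2.2), yields $[\![\nabla^2W]\!]_\tau\prec1$.

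By invariance, the last bound holds on every translate of $[0,\tau]$. For $\tau'=\tau^{1/2}$, it follows that
$$(\tau')^\alpha[\![\nabla^2W]\!]_{\tau'}\prec\tau'\tau^{\alpha-1}=\tau^{\alpha-1/2}.$$
If $\tau$ is a fixed negative power of $N$, Lemma 2.1 therefore gives $(H_{\tau'})$. The hypothesis holds for $\tau=N^{-2}$, since $\sup_t\|\nabla^2W\|\prec N^\delta$. By induction, it holds for $\tau=N^{-2^{-j}}$ for every fixed $j$.

It remains to pass from $\mathbf a,\mathbf b$ to (3.1). With $c_K=c_K(G^\flat)$,
$$b_{M'}(G)-b_M(G)-\mathbf b=-(c_{M'}-c_{L_1})v-(c_{M'}-c_M)u_M.$$
Hence $[\![b_{M'}(G)-b_M(G)]\!]_\tau\prec M^{-\gamma_0}$ by Lemmas 2.4 and 5.2. Next, with $b_K=b_K(V^\flat)$ and $c_K=c_K(V^{\flat\flat})$,
$$\begin{aligned}a_{M'}-a_M-\mathbf a={}&-v\odot(b_{M'}-b_{L_1})-u_M\odot(b_{M'}-b_M)\\&-(c_{M'}-c_{L_1})\,v\odot u_{L_1}-(c_{M'}-c_{L_2})(v\odot y+v\otimes v)\\&-(c_{M'}-c_M)\,u_M\otimes u_M-c_{L_2}\mathsf C_{M,M'}.\end{aligned}$$
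The first line has seminorm $\prec L_1^{-\gamma_0}$, by (5.3) and Lemma 2.1. The other terms are $\prec L_2^{\delta-1}$, by Lemma 2.4. Thus
$$[\![a_{M'}-a_M]\!]_\tau\prec M^{-2\gamma}.$$

By invariance, passing from $[0,\tau]$ to $[0,T_0]$ costs at most a factor $CN^{2^{-j}}$. Since $j$ is arbitrary, both bounds hold on $[0,T_0]$. The other terms in $\Gamma_M$ are controlled by Lemma 2.4. ∎

## Appendix A. Proof of Lemma 5.1

We work on $\pi_{2N}L^2$, with orthonormal coordinates. For a vector field $R$, let
$$\mathrm d_\mu R=\langle Au,R\rangle-\operatorname{div}R,\qquad \mathrm d_\rho R=\mathrm d_\mu R+\langle\nabla W,R\rangle.$$
These are the adjoints of the gradient for $\mu$ and $\rho^\theta$, respectively. The number operator on the shell is $\mathrm d_\mu\mathsf C_{K,K'}\nabla$. Its inverse on conditionally centered functions is $\int_0^1P_s\,ds/s$. Since $\nabla P_s=sP_s\nabla$ in the directions of the shell,
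$$X=K^{-1}\mathrm d_\mu X''=K^{-1}\mathrm d_\rho X''-K^{-1}X''(\cdot,\nabla W).$$
The flow $\Psi_t$ preserves $\rho^\theta$, so
$$(\mathrm d_\rho R)\circ\Psi_t=\mathrm d_\rho\big((D\Psi_t)^{-1}R\circ\Psi_t\big).$$

Fix a flattening and an interval $I\subset[0,\tau]$ of length at least $N^{-C}$. Let $F$ be the matrix $\int_IX\,dt$, with $S(t)$ applied to all arguments. The two identities above give
$$F=\mathrm d_\rho R+E,\qquad\|E\|\prec\varepsilon|I|.$$
Here $R$ is the time integral of $K^{-1}X''$, with $m^{-1}$ acting on the last tensor factor. Likewise, $\nabla F$ is the time integral of $KX'$, with $m^{\mathsf T}$ acting on that factor. By $(H_\tau)$ and Lemma 2.1,
$$r:=\|R\|\,\|\nabla F\|\prec\varepsilon^2|I|^{2\alpha}.$$

Replace $F,E$ and each component $R_k$ by its symmetric dilation $\begin{pmatrix}0&F\\F^{\mathsf T}&0\end{pmatrix}$, and so on. The two placements of the last argument then show that
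$$\Big\|\sum_kR_k^2\Big\|^{1/2}\Big\|\sum_k(\partial_kF)^2\Big\|^{1/2}\le r.$$

Choose a smooth function $0\le\chi_0\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\chi=\chi_0\Big(N^{-1}\big(\|\pi_{2N}u_0\|+\sup_{t\le\tau}\|m(t)\|\big)\Big).$$
Then $\rho^\theta(\chi<1)\lesssim_DN^{-D}$ for all $D$. On the support of $\chi$, (2.3) and Duhamel's formula for $\nabla m$ show that $\nabla\chi$, $F$, $\nabla F$, $R$ and $E$ are all $O(N^C)$.

Let $q$ be a fixed even integer, and take expectations under $\rho^\theta$. Integrating by parts in one factor of $F$ gives
$$\begin{aligned}\mathbb E\,\chi\operatorname{tr}F^q={}&\sum_{a+b=q-2}\sum_k\mathbb E\,\chi\operatorname{tr}(F^a\partial_kF\,F^bR_k)\\&+\mathbb E\,\chi\operatorname{tr}(F^{q-1}E)+O\big(N^{C_q}\rho^\theta(\chi<1)\big).\end{aligned}$$
In an eigenbasis of $F$, use $|\lambda_i|^a|\lambda_j|^b\le|\lambda_i|^{q-2}+|\lambda_j|^{q-2}$ and Cauchy–Schwarz in the remaining indices. This gives
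$$\Big|\sum_k\operatorname{tr}(F^a\partial_kF\,F^bR_k)\Big|\le2r\operatorname{tr}|F|^{q-2}.$$
The dimension is at most $N^C$, with $C$ independent of $q$. Young's inequality for products therefore yields
$$\mathbb E\,\chi\operatorname{tr}F^q\lesssim_qN^C\,\mathbb E\,\chi\big(r^{q/2}+\|E\|^q\big)+N^{C_q}\rho^\theta(\chi<1)\lesssim_qN^{C+1}(\varepsilon|I|^\alpha)^q.$$
Since $q$ is arbitrary, Markov's inequality gives $\|F\|\prec\varepsilon|I|^\alpha$.

Finally, take a union bound over the flattenings and over intervals with endpoints in a grid of spacing $N^{-C}$. The polynomial bound on $X$ handles the remaining short intervals. ∎

## References

1. J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).
2. A. Chandra, M. Hairer, H. Shen, *The dynamical sine-Gordon model in the full subcritical regime*, arXiv:1808.02594.
3. S. Chatterjee, *Stein's method for concentration inequalities*, Probab. Theory Related Fields 138 (2007).
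4. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
5. Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures and global strong solutions for nonlinear Schrödinger equations in dimension two*, Ann. of Math. 200 (2024).
6. L. Erdős, A. Knowles, H.-T. Yau, *Averaging fluctuations in resolvents of random band matrices*, Ann. Henri Poincaré 14 (2013).
7. J. Fröhlich, *Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems*, Comm. Math. Phys. 47 (1976).
8. M. Gubinelli, *Rough solutions for the periodic Korteweg–de Vries equation*, Commun. Pure Appl. Anal. 11 (2012).
9. M. Hairer, H. Shen, *The dynamical sine-Gordon model*, Comm. Math. Phys. 341 (2016).
10. J. Junnila, E. Saksman, C. Webb, *Imaginary multiplicative chaos: moments, regularity and connections to the Ising model*, Ann. Appl. Probab. 30 (2020).
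11. L. Mackey, M. Jordan, R. Chen, B. Farrell, J. Tropp, *Matrix concentration inequalities via the method of exchangeable pairs*, Ann. Probab. 42 (2014).
12. I. Nourdin, G. Peccati, *Stein's method on Wiener chaos*, Probab. Theory Related Fields 145 (2009).
13. T. Oh, T. Robert, P. Sosoe, Y. Wang, *Invariant Gibbs dynamics for the dynamical sine-Gordon model*, Proc. Roy. Soc. Edinburgh Sect. A 151 (2021).
14. T. Oh, L. Thomann, *A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schrödinger equations*, Stoch. Partial Differ. Equ. Anal. Comput. 6 (2018).
15. T. Robert, *Invariant Gibbs measure for a Schrödinger equation with exponential nonlinearity*, arXiv:2104.14348.
16. L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
17. Y. Zine, *Hyperbolic sine-Gordon model beyond the first threshold*, preprint (2025).
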